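# A 1.3-Approximation for Steiner Tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(1.298+\varepsilon)$-approximation for the Steiner tree problem in general graphs. The best previous ratio, from 2010, was $\ln 4+\varepsilon\approx1.386$. We also prove that the partition relaxation of Könemann, Pritchard and Tan, equivalently the hypergraphic relaxation, has integrality gap strictly below $\ln 4$.

## 1. Introduction

An instance of the Steiner tree problem is a connected graph $G=(V,E)$ with edge costs $c\ge0$ and terminals $R\subseteq V$. The goal is a cheapest tree containing $R$. Its cost is denoted $\mathrm{OPT}$.

### Previous results

Zelikovsky [Z] was the first to beat the ratio 2. A series of greedy algorithms then led to the ratio $1.55$ of Robins and Zelikovsky [RZ]. Könemann, Pritchard and Tan [KPT] explained that algorithm through the partition relaxation

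$$\mathrm{HYP}=\min\Big\{\sum_K c(K)x_K:\ \sum_K \mathrm{rc}^\pi_K\,x_K\ge|\pi|-1\ \text{ for all partitions }\pi\text{ of }R,\ x\ge0\Big\}.$$

Here $K$ ranges over *full components*, the trees whose terminals are exactly their leaves. The number $\mathrm{rc}^\pi_K+1$ counts the parts of $\pi$ that meet $K$. This LP is equivalent to the other hypergraphic relaxations [CKP].

The best known bounds are as follows; see [PT] for a 2026 account.

- **Approximation ratio.** Byrka, Grandoni, Rothvoß and Sanità [BGRS] obtained $\ln4+\varepsilon$, which Traub and Zenklusen [TZ] matched by local search. Better ratios are known in special cases: $73/60$ for quasi-bipartite graphs [BGRS, GORZ], and about $1.354$ for Steiner-claw-free graphs [HJS]. Beating $96/95$ is NP-hard [CC].
- **Integrality gap of HYP.** It is at most $\ln 4$, by Goemans, Olver, Rothvoß and Zenklusen [GORZ]. It is at least $8/7$, by an example of Skutella given in [KPT].

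### New results

**Theorem 1.** For every fixed $\varepsilon>0$, the Steiner tree problem has a deterministic polynomial-time $(1.298+\varepsilon)$-approximation algorithm.

**Theorem 2.** There is an absolute constant $\delta>0$ such that $\mathrm{OPT}\le(\ln4-\delta)\,\mathrm{HYP}$ on every instance.

The gain in Theorem 2 is very small: our proof gives $\delta=2^{-217}$. The exponent of the running time in Theorem 1 is $2^{O(1/\varepsilon)}$.

Both theorems come from rounding a set-cover LP. Fix a root $r\in R$. For $A\subseteq R\setminus\{r\}$, let $\mathrm{st}(A)$ be the minimum cost of a tree containing $A\cup\{r\}$. Define

$$\mathrm{COV}_k=\min\Big\{\sum_{1\le|A|\le k}\mathrm{st}(A)\,x_A:\ \sum_{A\ni s}x_A=1\ \text{ for all }s\in R\setminus\{r\},\ x\ge0\Big\}.$$

Since $\mathrm{st}$ is monotone, replacing "$=1$" by "$\ge1$" does not change the value.

**Theorem 3.** For every instance and every $k\ge 1$, there is a Steiner tree of cost at most $1.298\cdot\mathrm{COV}_k$. For fixed $k$, it can be found in deterministic polynomial time.

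### Method

For fixed $k$, the value $\mathrm{COV}_k$ can be far larger than $\mathrm{OPT}$, because every set pays for its own connection to the root. Section 2 removes this obstacle. It splits an instance by distance scale, at a loss of $1+\varepsilon$, into instances in which these connections are negligible.

In the rounding of [BGRS], a chosen component only merges its terminals with one another. In ours (Section 3), every covered terminal is connected to the root. An uncovered terminal may therefore attach to *any* covered one, and this choice can be made afresh at every step. Section 4 turns that freedom into the ratio $1.298$. Section 5 proves Theorem 2.

We borrow several ideas. Charging each step to the cost of a shrinking residual solution comes from [BGRS], as does the path decomposition in Section 4. Greedy descent on a potential follows [GORZ]. Cutting at randomly shifted levels is in the spirit of Borchers and Du [BD], though our levels are distance scales. The quantity $\sigma(e)$ below appears in Mehlhorn's algorithm [M].

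## 2. Reduction to the covering LP

Let $d$ be the shortest-path distance in $G$. We may assume that costs are integers and that distinct terminals are at distance at least 1. For $\lambda>0$, the *$\lambda$-clusters* are the components of the graph on $R$ that joins the pairs at distance less than $\lambda$.

Fix an integer $L\ge1$, and let $m$ be the least positive integer with $2^{(m-1)L}>c(E)$. For a *shift* $u\in[0,L)$ and $0\le i\le m$, put

$$\theta_i=2^{iL-u},\qquad \lambda_i=2^{iL-\lfloor u\rfloor}.$$

Then $\theta_i\le\lambda_i<2\theta_i$. The $\lambda_0$-clusters are singletons, and $R$ is a single $\lambda_m$-cluster.

For $0\le i<m$, build an instance $I_i$ from $G$ as follows. Contract each $\lambda_i$-cluster to one terminal, and take the cluster of $r$ as the root. Then add a *virtual edge* of cost $\lambda_{i+1}$ from the root to every other terminal. These instances depend only on $\lfloor u\rfloor$.

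**Lemma 4.** Given Steiner trees $T_i$ for all the $I_i$, one can find in polynomial time a Steiner tree of $G$ of cost at most $\sum_i c(T_i)$.

*Proof.* Process $i=0,\dots,m-1$. Assume that the edges bought so far connect the terminals of each $\lambda_i$-cluster. Buy the non-virtual edges of $T_i$. If $T_i$ has $z$ virtual edges, the terminals now lie in at most $z+1$ components.

While two terminals at distance less than $\lambda_{i+1}$ lie in different components, buy a shortest path between them. This happens at most $z$ times, so the virtual edges pay for these paths. Afterwards each $\lambda_{i+1}$-cluster is connected. ∎

For a vertex $v$, let $\tau(v)$ be a nearest terminal and let $\rho(v)=d(v,\tau(v))$. For an edge $e=vw$ and a tree $K$, put

$$\sigma(e)=\rho(v)+c_e+\rho(w),\qquad \sigma(K)=\max_{e\in K}\sigma(e).$$

The triangle inequality gives $\sigma(e)\ge2\rho(v)$ and $\sigma(e)\ge d(\tau(v),\tau(w))$.

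**Lemma 5.** Let $K$ be a tree in $G$ with at least one edge. For every shift there are subgraphs $K_i$ of $I_i$ with the following properties.

- (a) If $\sigma(K)\ge\theta_{i+1}$, then $K_i$ connects every $\lambda_i$-cluster that meets $K$ to the root.
- (b) If $\sigma(K)<\theta_{i+1}$, then $K_i$ connects these clusters to each other.
- (c) If $\sigma(K)<\theta_i$, then $K$ meets at most one $\lambda_i$-cluster.

Moreover, for a uniformly random shift, $\mathbb E\sum_i c(K_i)\le(1+9/L)\,c(K)$.

*Proof.* Consider pairs $(v,e)$, where $e$ is an edge of $K$ and $v$ is an end of $e$. Such a pair *crosses* $\theta$ if $2\rho(v)<\theta\le\sigma(e)$. Let $\chi(\theta)$ be the number of pairs that cross $\theta$. Then

$$\int_0^\infty\chi(\theta)\,d\theta=\sum_{e=vw\in K}\big(2\sigma(e)-2\rho(v)-2\rho(w)\big)=2c(K).\tag{1}$$

Let $K_i$ consist of the images in $I_i$ of the following:

- the edges $e\in K$ with $\theta_i\le\sigma(e)<\theta_{i+1}$;
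- a shortest $v$–$\tau(v)$ path, for each pair $(v,e)$ that crosses $\theta_i$ or $\theta_{i+1}$;
- the virtual edge at the cluster of $\tau(v)$, for each pair $(v,e)$ that crosses $\theta_{i+1}$, unless that cluster is the root.

Let $\hat v$ be the cluster of $\tau(v)$ if $2\rho(v)<\theta_i$, and let $\hat v=v$ otherwise. In particular, each terminal is mapped to its own cluster.

Consider an edge $e=vw$ of $K$. If $\sigma(e)<\theta_i$, then $\hat v=\hat w$. This proves (c). If $\theta_i\le\sigma(e)<\theta_{i+1}$, then $e\in K_i$. Also $K_i$ connects $v$ to $\hat v$, because either they are equal or $(v,e)$ crosses $\theta_i$. The same holds for $w$. Hence $K_i$ connects $\hat v$ to $\hat w$ whenever $\sigma(e)<\theta_{i+1}$. This proves (b).

For (a), walk in $K$ from a terminal $s$ towards an edge with $\sigma\ge\theta_{i+1}$. Stop at the first vertex $v$ incident with such an edge $e$. By the previous paragraph, $K_i$ connects $\hat s$ to $\hat v$. Either $v=s$, or $v$ lies on an edge with $\sigma<\theta_{i+1}$. In both cases $2\rho(v)<\theta_{i+1}$, so $(v,e)$ crosses $\theta_{i+1}$. Thus $K_i$ connects both $v$ and $\tau(v)$, and hence $\hat v$, to the root.

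Finally we bound the cost. A pair that crosses $\theta_i$ contributes a path of cost at most $\theta_i/2$ to each of $K_{i-1}$ and $K_i$. It also contributes at most one virtual edge, of cost $\lambda_i<2\theta_i$, to $K_{i-1}$. Therefore

$$\sum_i c(K_i)\le c(K)+3\sum_{i=0}^m\theta_i\,\chi(\theta_i).$$

The variable $\theta_i$ has density $1/(\theta L\ln2)$ on $(2^{(i-1)L},2^{iL}]$, and these intervals are disjoint. By (1), the last term has expectation at most $6c(K)/(L\ln2)\le9c(K)/L$. ∎

**Lemma 6.** For $k=L\,2^{L+1}$, we have $\mathrm{COV}_{2k}(I_i)\le(1+1/L)\,\mathrm{OPT}(I_i)$.

*Proof.* Let $I_i$ have $n$ non-root terminals. Distinct terminals of $I_i$ are at distance at least $\lambda_i$. Doubling an optimal tree gives a closed walk through all terminals, so $n\lambda_i\le2\,\mathrm{OPT}(I_i)$.

Root an optimal tree at the root of $I_i$. Using zero-cost edges, make it binary, with the non-root terminals as its leaves. While at least $k$ of these remain, take a lowest node with at least $k$ remaining terminals below it. It has at most $2k$ of them. Cut off its subtree, and join that subtree to the root by one virtual edge. At the end, the remaining terminals are connected to the root by the remaining edges.

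This partitions the non-root terminals into sets $A$ of size at most $2k$ with

$$\sum_A\mathrm{st}(A)\le\mathrm{OPT}(I_i)+\frac nk\,2^L\lambda_i\le(1+1/L)\,\mathrm{OPT}(I_i).\qquad∎$$

**Proof of Theorem 1, given Theorem 3.** For each of the $L$ values of $\lfloor u\rfloor$, apply Theorem 3 to $\mathrm{COV}_{2k}(I_i)$ for all $i$, and combine the trees by Lemma 4. Return the cheapest result. This takes polynomial time for fixed $L$.

Apply Lemma 5 to an optimal tree $K$. Since $r\in K$, parts (a) and (b) show that $K_i$ connects all terminals of $I_i$. So some shift has $\sum_i\mathrm{OPT}(I_i)\le(1+9/L)\,\mathrm{OPT}$. By Lemma 6, the output costs at most

$$1.298\,(1+1/L)(1+9/L)\,\mathrm{OPT}.$$

Taking $L=O(1/\varepsilon)$ large enough completes the proof. ∎

## 3. Rounding the covering LP

A *covering process* consists of finitely many sets $S$ of terminals, with rates $x_S>0$ that sum to 1 at each non-root terminal. Each set has an independent exponential clock of rate $x_S$. A non-root terminal is *alive* until the clock of a set containing it rings, and *dead* afterwards. Let $X_t$ be the set of terminals alive at time $t$.

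The heart of the paper is the following inequality, proved in Section 4.

**Proposition 7.** Let $T$ be a tree with nonnegative costs that contains $r$ and a set $A$ of non-root terminals. For $X\subseteq A$, let $\mathrm{cost}(X)$ be the minimum cost of an edge set of $T$ that connects each terminal of $X$ to some vertex of $(A\setminus X)\cup\{r\}$. Then every covering process satisfies

$$\int_0^\infty\mathbb E\,\mathrm{cost}(X_t\cap A)\,dt\le1.298\,c(T).$$

**Proof of Theorem 3.** Let $x$ be optimal for $\mathrm{COV}_k$, and consider the covering process that it defines. For $B\subseteq A$, let $C_A(B)$ be the minimum cost of an edge set of $G$ that connects each terminal of $B$ to $(A\setminus B)\cup\{r\}$. Put

$$\psi_A(B)=\int_0^\infty\mathbb E\,C_A(B\cap X_t)\,dt,\qquad \Psi(X)=\sum_Ax_A\,\psi_A(A\cap X).$$

Proposition 7, applied to an optimal tree on $A\cup\{r\}$, gives $\psi_A(A)\le1.298\,\mathrm{st}(A)$. Hence $\Psi(R\setminus\{r\})\le1.298\,\mathrm{COV}_k$.

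We have $\psi_A(\emptyset)=0$. For $B\ne\emptyset$, condition on the first clock to ring among the sets that meet $B$. Memorylessness gives

$$\psi_A(B)=\frac{C_A(B)+\sum_{S\cap B\ne\emptyset}x_S\,\psi_A(B\setminus S)}{\sum_{S\cap B\neq\emptyset}x_S}.\tag{2}$$

Equivalently, $C_A(B)=\sum_Sx_S\big(\psi_A(B)-\psi_A(B\setminus S)\big)$. Set $B=A\cap X$, multiply by $x_A$, and sum over $A$:

$$\sum_Ax_A\,C_A(A\cap X)=\sum_Sx_S\big(\Psi(X)-\Psi(X\setminus S)\big).$$

Sets disjoint from $X$ contribute zero to both sides. So if $X\ne\emptyset$, some set $A$ in the support of $x$ meets $X$ and satisfies

$$C_A(A\cap X)\le\Psi(X)-\Psi(X\setminus A).\tag{3}$$

The algorithm starts with $X=R\setminus\{r\}$. While $X\neq\emptyset$, it finds such a set $A$, buys an edge set attaining $C_A(A\cap X)$, and replaces $X$ by $X\setminus A$. At all times, every terminal outside $X$ is connected to $r$. By (3), the total cost is at most $\Psi(R\setminus\{r\})$.

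For fixed $k$, the LP has polynomial size. Each value $C_A(B)$, including $\mathrm{st}(A)=C_A(A)$, is a Steiner tree problem with at most $k+1$ terminals once $(A\setminus B)\cup\{r\}$ is contracted. It can therefore be computed in polynomial time [DW]. Recursion (2) has depth at most $k$, so it computes each $\psi_A$ exactly in polynomial time. ∎

## 4. Proof of Proposition 7

Write $q=e^{-t}$, $y=1-q$ and $X=X_t\cap A$. We must bound $\int_0^1\mathbb E\,\mathrm{cost}(X)\,dq/q$. We use one bound on $\mathbb E\,\mathrm{cost}(X)$ when few terminals are alive and another when many are.

### 4.1 Preparing the tree

Root $T$ at $r$. Delete non-terminal leaves, add zero-cost edges, and suppress non-terminal nodes of degree 2, so that the following holds. The root has one child, and the other leaves are exactly the terminals of $A$. Every remaining node has two children and is called *internal*. Sums over $p$ always range over the internal nodes.

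For a node $v\ne r$, define:

- $e_v$, the edge to its parent, and $c_v$, the cost of that edge;
- $h_v$, the distance from $v$ to a nearest leaf in its subtree, and $g_v=c_v+h_v$;
- $\kappa_v$, the total rate of the sets that contain a leaf of its subtree.

Call $v$ *full* if all leaves in its subtree are alive. This has probability $q^{\kappa_v}$. The value $\kappa_v$ is 1 at the leaves and is nondecreasing towards the root.

Name the children of an internal node $p$ as $a=a(p)$ and $b=b(p)$, so that

$$h_p=g_a\le g_b.$$

**We may assume that $\kappa_p\ge4/3$ for all internal $p$.** Otherwise, by monotonicity, some $p$ with two leaf children has $\kappa_p<4/3$. Delete the leaf $b$ and suppress $p$. This gives a tree $T'$ of cost $c(T)-c_b$.

A solution for $X\setminus\{b\}$ in $T'$ extends to a solution for $X$ in $T$. If $b$ is alive, add $e_b$. If in addition $a$ is dead, also add $e_a$. (If $a$ is alive, the solution already contains $e_a$.) The expected extra cost is at most $qc_b+(q-q^{\kappa_p})c_a$. Its integral against $dq/q$ is

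$$c_b+(1-1/\kappa_p)\,c_a\le1.25\,c_b.$$

So this case follows by induction on $|A|$.

**Padding.** Having made this assumption, insert two *dummy* internal nodes on the root edge, both at distance 0 from $r$. Attach a new terminal to each by a zero-cost edge, and give each new terminal its own clock of rate 1. This changes neither $c(T)$ nor $\mathrm{cost}(X)$. The dummy nodes have $c_p=h_p=0$ and $\kappa_p\ge2$. Every other internal node now has an internal parent and grandparent.

**Paths.** Let $\ell(v)$ be the leaf reached from $v$ by repeatedly moving to the child $a(\cdot)$. It lies at distance $h_v$ from $v$. The paths $P_s=\{e_v:\ell(v)=s\}$, for $s\in A$, partition the edges of $T$.

The path that reaches $r$ has cost 0. The other paths are in bijection with the internal nodes: the path for $p$ has top edge $e_{b(p)}$ and cost $g_{b(p)}$. Thus

$$c(T)=\sum_pg_{b(p)}.\tag{4}$$

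### 4.2 When few terminals are alive

**Lemma 8.** For every $q$,

$$\mathbb E\,\mathrm{cost}(X)\le q\,c(T)+\sum_p(q-q^{\kappa_p})\big(2g_{b(p)}-h_p-2c_p\big).$$

*Proof.* Buy $e_v$ for every full node $v$. At each internal node with exactly one full child, also buy a shortest path down to a leaf through the other child.

We claim that if $v$ is not full, then every leaf in its subtree is connected to a dead leaf. This is trivial for a leaf. For an internal node with no full child, it follows by induction. If exactly one child is full, its leaves are joined to a leaf below the other child, and induction applies again.

If the child of $r$ is full, then everything is connected to $r$. So the solution is feasible in all cases.

Let $m_v=q-q^{\kappa_v}$. Then $m_v=0$ at the leaves, and $0\le m_a,m_b\le m_p$. Node $v$ is full with probability $q-m_v$. The probability that $a$ is full and $b$ is not equals $m_p-m_a$, and symmetrically for $b$. The expected cost is therefore at most

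$$q\,c(T)-\sum_pc_pm_p+\sum_p\big[g_b(m_p-m_a)+g_a(m_p-m_b)\big].$$

The bracket equals

$$2g_bm_p-g_am_a-g_bm_b-(g_b-g_a)(m_p+m_a-m_b),$$

and the last product is nonnegative. Since $m$ vanishes at the leaves and $g$ vanishes at the child of $r$,

$$\sum_p(g_am_a+g_bm_b)=\sum_pg_pm_p=\sum_p(c_p+h_p)m_p.$$

Substituting gives the lemma. ∎

### 4.3 When many terminals are alive

A set $N$ of internal nodes is *upward closed* if it contains all internal ancestors of its members.

**Lemma 9.** For every $q$ and every upward closed set $N$,

$$\mathbb E\,\mathrm{cost}(X)\le q\,c(T)+q\sum_p\big(y^2h_p+qy\,c_p\big)+q\sum_{p\in N}qy^2\big((2+y)c_p-h_p\big).$$

*Proof.* We bound $\mathrm{cost}$ by a submodular function, pass to independent terminals, and then give an explicit solution.

**Step 1: a submodular upper bound.** Let $U$ be a set of edges. An internal node $p$ is a *top* of $U$ if $U$ contains an edge at $p$ but $e_p\notin U$. Put

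$$F(U)=c(U)+\sum_{p\text{ a top of }U}h_p=c(U)+\sum_ph_p\big(\mathbf 1[U\text{ has an edge at }p]-\mathbf 1[e_p\in U]\big).$$

This is a coverage function plus a linear function, so it is submodular. Let $P(X)=\bigcup_{s\in X}P_s$, and define

$$f(X)=\min\{F(U):U\supseteq P(X)\}.$$

If $U$ and $U'$ attain $f(X)$ and $f(X')$, then $U\cup U'\supseteq P(X\cup X')$ and $U\cap U'\supseteq P(X\cap X')$. So $f$ is submodular too.

We also have $\mathrm{cost}(X)\le f(X)$. To see this, let $U\supseteq P(X)$. Every live terminal lies in a component of $U$ whose highest node is either $r$ or a top $p$. For a top $p$, the edge $e_p\in P_{\ell(p)}$ is missing from $U$, so $\ell(p)$ is dead. Adding the path from each top $p$ to $\ell(p)$ gives a feasible solution of cost at most $F(U)$.

**Step 2: independence is the worst case for $f$.** This is a standard comparison (see [CV]), and we include the argument. The indicators $\mathbf 1[s\in X]$ are nondecreasing functions of independent bits, namely the bits "clock $S$ has not rung". Fix $s$ and write

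$$f(X)=f(X\setminus\{s\})+\mathbf 1[s\in X]\,\Delta,\qquad\Delta=f(X\cup\{s\})-f(X\setminus\{s\}).$$

By submodularity, $\Delta$ is a nonincreasing function of $X\setminus\{s\}$. Harris's inequality [H] says that a nondecreasing and a nonincreasing function of independent bits have nonpositive covariance. Hence $\mathbb E\big[\mathbf 1[s\in X]\Delta\big]\le q\,\mathbb E\Delta$.

So replacing $\mathbf 1[s\in X]$ by a fresh independent bit of mean $q$ does not decrease $\mathbb Ef(X)$. Afterwards all indicators are still nondecreasing functions of independent bits, and we can repeat this for every $s$. It remains to bound $\mathbb Ef(X)$ when the terminals are alive independently, each with probability $q$.

**Step 3: a choice of $U$.** Call an internal node $p$ *touched* if $P(X)$ has an edge at $p$. This means that $\ell(a(p))$ or $\ell(b(p))$ is alive. Call $p$ *stranded* if it is a top of $P(X)$. This means that $\ell(a(p))$ is dead and $\ell(b(p))$ is alive, which has probability $qy$.

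Start with $U=P(X)$, whose expected cost is $q\,c(T)$. For each stranded non-dummy node $p$, with parent $p'$ and grandparent $p''$, do the following:

- If $p'$ is touched, add $e_p$.
- If $p'$ is untouched, $p''$ is touched and $p\in N$, add $e_p$ and $e_{p'}$.

The words "touched" and "stranded" always refer to $P(X)$. Each added path ends at a touched node, so no new top is created.

Condition on $p$ being stranded. Then $p'$ is touched exactly when $\ell(\text{sibling of }p)$ is alive. If that leaf is dead, then $p''$ is touched exactly when $\ell(\text{sibling of }p')$ is alive. The four leaves involved are distinct. Hence a non-dummy node $p$ remains a top with probability

$$qy^2\ \text{ if }p\notin N,\qquad qy^3=qy^2-q^2y^2\ \text{ if }p\in N.$$

For a non-dummy $p$, the edge $e_p$ can be added in three ways.

1. The node $p$ is stranded and $p'$ is touched. This has probability $q^2y$.
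2. The node $p\in N$ is stranded, $p'$ is untouched and $p''$ is touched. This has probability $q^2y^2$.
3. The node $p$ is untouched, $p'$ is touched, and some child $v\in N$ of $p$ is stranded. This forces $p\in N$. The first two conditions together have probability $qy^2$. The third requires one of at most two further leaves $\ell(b(v))$ to be alive. The probability is at most $qy^2(1-y^2)=q^2y^2(1+y)$.

So $e_p$ is added with probability at most $q^2y$ if $p\notin N$, and at most $q^2y+q^2y^2(2+y)$ if $p\in N$. Dummy nodes contribute nothing, since they have $c_p=h_p=0$. Adding up these contributions to $\mathbb EF(U)$ proves the lemma. ∎

### 4.4 Integration

Let $q_0=0.149$ and $q_1=0.285$. For each internal node put

$$\mu_p=\int_0^{q_0}(q-q^{\kappa_p})\,\frac{dq}q=q_0-\frac{q_0^{\kappa_p}}{\kappa_p}.$$

Since $\kappa_p\ge4/3$ and $q_0^{1/3}<0.6$, we have $0.08<0.55\,q_0\le\mu_p\le0.149$. Write

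$$\mu_p=0.08+0.069\,\nu_p,\qquad\nu_p\in[0,1].$$

The numbers $\nu_p$ are nondecreasing towards the root. So for $\xi$ uniform in $[0,1]$, the set $N_\xi=\{p:\nu_p>\xi\}$ is upward closed and contains $p$ with probability $\nu_p$.

We apply:

- Lemma 8 for $q\le q_0$;
- Lemma 9 with $N=\emptyset$ for $q_0<q\le q_1$;
- Lemma 9 averaged over $N=N_\xi$ for $q>q_1$.

This gives

$$\int_0^1\mathbb E\,\mathrm{cost}(X)\frac{dq}q\le c(T)+\sum_p\Big[2\mu_pg_{b(p)}+(\alpha_0-\nu_p\alpha_1-\mu_p)h_p+(\beta_0+\nu_p\beta_1-2\mu_p)c_p\Big].\tag{5}$$

With $Y=1-q_1=0.715$, the four constants are

$$\begin{aligned}
\alpha_0&=\int_{q_0}^1y^2\,dq=\frac{(1-q_0)^3}3<0.20544,\\
\alpha_1&=\int_{q_1}^1qy^2\,dq=\frac{Y^3}3-\frac{Y^4}4>0.05650,\\
\beta_0&=\int_{q_0}^1qy\,dq=\frac16-\frac{q_0^2}2+\frac{q_0^3}3<0.15667,\\
\beta_1&=\int_{q_1}^1qy^2(2+y)\,dq=\frac{2Y^3}3-\frac{Y^4}4-\frac{Y^5}5<0.14098.
\end{aligned}$$

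For $\nu\in[0,1]$ and $\mu=0.08+0.069\,\nu$, we claim that

$$\beta_0+\nu\beta_1\le2\mu\qquad\text{and}\qquad\alpha_0-\nu\alpha_1\le0.298-\mu.$$

Both inequalities are affine in $\nu$, so it suffices to check the endpoints. At $\nu=0$ they follow from $0.15667\le0.16$ and $0.20544\le0.218$. At $\nu=1$ they follow from $0.29765\le0.298$ and $0.14894\le0.149$.

The bracket in (5) is therefore at most

$$2\mu_pg_{b(p)}+(0.298-2\mu_p)h_p\le0.298\,g_{b(p)},$$

where we used $2\mu_p\le0.298$ and $h_p\le g_{b(p)}$. By (4), the right side of (5) is at most $1.298\,c(T)$. This proves Proposition 7, and with it Theorems 3 and 1. ∎

## 5. The integrality gap of the partition relaxation

Let $x$ be an optimal solution of HYP. We prove two upper bounds on $\mathrm{OPT}$. The first beats $\ln 4$ when $\sum_Kx_K\sigma(K)$ is small, and the second beats it otherwise.

### 5.1 A bound from the covering LP

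Fix a shift and an index $i$. Let $K$ be a full component that meets at least two $\lambda_i$-clusters, and let $A_K$ be the set of non-root clusters that it meets. Give $A_K$ weight $x_K$. For each non-root cluster $Q$, the constraint for the partition $\{Q,R\setminus Q\}$ shows that $Q$ is covered with total weight at least 1. So these weights form a fractional cover in $I_i$.

By Lemma 5(c), we have $\sigma(K)\ge\theta_i$. If $\sigma(K)\ge\theta_{i+1}$, then $K_i$ connects $A_K$ to the root. Otherwise $K_i$ does so after adding at most one virtual edge. For each $K$, this second case occurs for at most one $i$, and the extra edge costs

$$\lambda_{i+1}\le2^{L+1}\theta_i\le2^{L+1}\sigma(K).$$

Apply Theorem 3 to every $I_i$ with no restriction on set size, and combine the trees by Lemma 4. Averaging over the shift gives, for every $L$,

$$\mathrm{OPT}\le1.298\Big((1+9/L)\,\mathrm{HYP}+2^{L+1}\sum_Kx_K\,\sigma(K)\Big).\tag{6}$$

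### 5.2 A bound from witness trees

A *witness tree* [BGRS] for $K$ is a spanning tree $W_K$ on the terminals of $K$. Each of its edges stands for the path in $K$ between its ends. For $W'\subseteq W_K$ and $e\in K$, let $w_e(W')$ be the number of edges of $W'$ whose path uses $e$. Put

$$\Phi_K(W')=\sum_{e\in K}c_e\,H(w_e(W')),$$

where $H(w)=1+\frac12+\dots+\frac1w$ and $H(0)=0$.

The next lemma is essentially known [GORZ, TZ]. We include a short proof following the local-search argument of [TZ].

**Lemma 10.** For any choice of witness trees, $\mathrm{OPT}\le\sum_Kx_K\,\Phi_K(W_K)$.

*Proof.* A *configuration* is a spanning tree $W$ on $R$ whose edges are divided into groups. Each group $W'$ is assigned a full component $K$ with $W'\subseteq W_K$. The potential of the configuration is the sum of $\Phi_K(W')$ over its groups. Configurations exist, because the full components connect $R$. Take one of minimum potential.

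Give an edge $f$ in group $W'$ the weight $\omega(f)=\sum_e c_e/w_e(W')$, summed over the edges $e$ on its path. The paths together connect $R$, so $\omega(W)\ge\mathrm{OPT}$. Since $H(w)-H(w-j)\ge j/w$, deleting a set $D\subseteq W$ lowers the potential by at least $\omega(D)$.

Let $\pi_\theta$ be the partition of $R$ into the components formed by the edges of weight at most $\theta$. By Kruskal's algorithm,

$$\omega(W)=\int_0^\infty(|\pi_\theta|-1)\,d\theta.$$

Identifying the terminals of a full component $K$ lowers $|\pi_\theta|$ by $\mathrm{rc}_K^{\pi_\theta}$. So a minimum spanning tree of $W$ after this identification omits a set $D$ of weight $\int_0^\infty\mathrm{rc}_K^{\pi_\theta}\,d\theta$.

Now $(W\setminus D)\cup W_K$ is a configuration, with $W_K$ as a new group. Minimality gives $\Phi_K(W_K)\ge\omega(D)$. Hence

$$\sum_Kx_K\Phi_K(W_K)\ge\int_0^\infty\sum_Kx_K\,\mathrm{rc}_K^{\pi_\theta}\,d\theta\ge\int_0^\infty(|\pi_\theta|-1)\,d\theta\ge\mathrm{OPT}.\qquad∎$$

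We use the random witness tree of [BGRS] and keep track of the slack near its starting edge. Make all non-leaf nodes of $K$ have degree 3, by suppressing nodes of degree 2 and adding zero-cost edges. Let $e_0$ be the edge that contains an original edge attaining $\sigma(K)$. Every leaf-to-leaf path through $e_0$ has cost at least $\sigma(K)$.

Orient $K$ away from $e_0$. Let $j_e$ be the depth of edge $e$, with $j_{e_0}=0$. Each non-leaf node marks one of its two child edges, uniformly and independently. Following marked edges downwards leads from any node to a leaf. For each unmarked edge, including $e_0$, join the two leaves reached in this way from its ends. These pairs form a witness tree $W_K$.

An unmarked edge has $w_e=1$. For a marked edge, $w_e$ is one more than the value on its parent edge. So $\Pr[w_e\ge i]=2^{1-i}$ for $1\le i\le j_e+1$, and this probability is 0 for larger $i$. Since $\sum_{i\ge1}2^{1-i}/i=\ln4$,

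$$\mathbb E\,H(w_e)\le\ln4-\frac{2^{-j_e}}{2(j_e+2)}.$$

Define

$$\gamma(K)=\sum_{e\in K}\frac{2^{-j_e}c_e}{2(j_e+2)},\qquad\Gamma=\sum_Kx_K\gamma(K).$$

Taking expectations in Lemma 10 gives

$$\mathrm{OPT}\le\ln4\cdot\mathrm{HYP}-\Gamma.\tag{7}$$

The witness path created by $e_0$ contains an edge $e$ with probability $2^{-j_e}$. Splitting the edges at any depth $J$, we obtain

$$\sigma(K)\le\sum_e2^{-j_e}c_e\le2(J+2)\,\gamma(K)+2^{-J}c(K).\tag{8}$$

### 5.3 Proof of Theorem 2

Take $L=200$ and $J=211$, and substitute (8) into (6):

$$\mathrm{OPT}\le1.298\,(1.045+2^{-10})\,\mathrm{HYP}+1.298\cdot426\cdot2^{201}\,\Gamma\le1.36\,\mathrm{HYP}+2^{211}\,\Gamma.$$

If $\Gamma\le2^{-217}\,\mathrm{HYP}$, this gives $\mathrm{OPT}\le1.376\,\mathrm{HYP}$. Otherwise (7) gives $\mathrm{OPT}\le(\ln4-2^{-217})\,\mathrm{HYP}$. In both cases the theorem holds with $\delta=2^{-217}$. ∎
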